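\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\title[Rigidity for universal lattices]{Quasi-homomorphism rigidity\\ for universal lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\IK}{{\mathbb K}}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\SL}{\mathrm{SL}}
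\newcommand{\GL}{\mathrm{GL}}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\diag}{diag}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\TTT}{\ensuremath{(\mathrm{TTT})}}
\newcommand{\Tp}{\ensuremath{(\mathrm{T_P})}}
\begin{document}
\begin{abstract}
Ozawa's property $\mathrm{(TTT)}$ is a strong form of Kazhdan's property
$\mathrm{(T)}$ which forces quasi-homomorphisms into amenable or hyperbolic
groups to be bounded. We prove that $\mathrm{EL}_n(R)$ has this property
for every $n\geq3$ and every finitely generated commutative ring $R$,
without any bounded generation hypothesis. In particular, the universal
lattices $\mathrm{SL}_n({\mathbb Z}[t_1,\ldots,t_r])$ have property
$\mathrm{(TT)}$, which answers a question of Mimura. Commutativity
cannot be dropped: the elementary groups over the free ring on two
generators admit unbounded quasimorphisms.
\end{abstract}
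\maketitle

\section{Introduction}
Ozawa (\cite{ozawa}) introduced property {\TTT} as a strengthening of
property (TT) of Burger and Monod (\cite{bm}), and established it for
$\SL_n(\IK)$ and its lattices, where $\IK$ is a local field and $n\geq3$.
Dumas (\cite{dumas}) extended this to all simple algebraic groups of rank
at least two over local fields, and to their lattices.
This paper concerns matrix groups over general rings, most of which are not
lattices in algebraic groups. \textbf{All rings are unital, and they are
commutative except in Theorem~\ref{noncomm} and Section~\ref{sec:nc}.}

\begin{defn}
Let $\G$ be a countable group and $\cH$ a Hilbert space. A map
$b\colon\G\to\cH$ is a \emph{wq-cocycle} if there is a map
$\pi\colon\G\to\cU(\cH)$ with
\[
\sup_{g,h\in\G}\|b(gh)-b(g)-\pi(g)b(h)\|<+\infty,
\]
and a \emph{quasi-cocycle} if $\pi$ can be taken to be a representation.
\emph{Property \TTT} (resp.\ (TT)) means that all wq-cocycles
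(resp.\ quasi-cocycles) on $\G$ are bounded.
\end{defn}

Let $\EL_n(R)$ be the group generated by the elementary matrices
$E_{i,j}(a)=1+ae_{i,j}$, where $i\neq j$ and $a\in R$.
For finitely generated $R$ and $n\geq3$, Theorem~5 in \cite{ozawa} gives
property {\TTT} for $\EL_n(R)$, provided that this group is boundedly
generated by elementary matrices. As far as we know, that hypothesis is
open even for $R=\IZ[t]$. For the ring $\IC[t]$ it is false (\cite{vdk}).
Our main result removes it.

\begin{thmA}\label{main}
Let $R$ be a finitely generated commutative ring and $n\geq3$.
Then $\EL_n(R)$ and its finite index subgroups have property \TTT.
\end{thmA}

This applies to the \emph{universal lattices} $\SL_n(\IZ[t_1,\ldots,t_r])$,
which are generated by elementary matrices (\cite{suslin}).
Shalom and Vaserstein (\cite{shalom:icm,vaserstein}) proved property (T)
for them. Mimura (\cite{mimura:banach,mimura:tt}) proved that their
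quasi-cocycles are bounded when $\pi$ has no nonzero invariant vector, and
asked whether they have property (TT) (Question 2.9 in \cite{mimura:tt}).
Theorem~\ref{main} answers this.

Recall that $q\colon\G\to G$ is a \emph{quasi-homomorphism} if the set of
all $q(gh)^{-1}q(g)q(h)$ is relatively compact, and a \emph{quasimorphism}
if moreover $G=\IR$.

\begin{corA}\label{cor}
Let $n\geq3$.
\begin{enumerate}
\item If $\G$ is as in Theorem~\ref{main} and $G$ is a second countable
locally compact group with a proper wq-cocycle (for instance, an amenable
or a hyperbolic group), then all quasi-homomorphisms $\G\to G$ have
relatively compact image.
\item For every commutative ring $R$, all quasimorphisms on $\EL_n(R)$ are
bounded. Hence the stable commutator length vanishes on $\EL_n(R)$.
\end{enumerate}
\end{corA}

In answer to a question of Ab\'ert and Monod, the second assertion was
proved in \cite{mimura:euclid} for Euclidean rings and $n\geq6$.

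Theorem~\ref{main} fails for $n=2$, because $\SL_2(\IZ)$ is virtually free.
Since Ershov and Jaikin-Zapirain (\cite{ej}) proved property (T) for
$\EL_n(R)$, $n\geq3$, over all finitely generated associative rings, one
might expect commutativity to be unnecessary. We show that it is needed.

\begin{thmA}\label{noncomm}
Let $\IZ\ip{x,y}$ be the free associative ring on two generators.
For every $n\geq2$, the group $\EL_n(\IZ\ip{x,y})$ admits an unbounded
quasimorphism. In particular, it does not have property $\mathrm{(TT)}$.
\end{thmA}

By \cite{ozawa}, a wq-cocycle on a group as in Theorem~\ref{main} is
bounded on the elementary matrices it contains. The problem is to pass
from these to the whole group. We do not settle the bounded generation
problem. Instead, we prove that a failure of bounded generation could not
be seen in Hilbert space.

\begin{defn}
A pseudo-metric $d$ on a group $\G$ is \emph{Hilbertian} if
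$d(x,y)=\|F(x)-F(y)\|$ for some map $F$ from $\G$ into a Hilbert space.
It is \emph{$D$-invariant} if $|d(gx,gy)-d(x,y)|\le D$ for all $g,x,y\in\G$.
A \emph{$D$-gauge} on $\EL_n(R)$ is a $D$-invariant Hilbertian
pseudo-metric such that $d(1,E)\le D$ for all elementary matrices $E$.
\end{defn}

\begin{thmA}\label{gauge}
For each $n\geq3$ there is a constant $C$ with the following property.
If $R$ is a commutative ring generated by $r$ elements and $D>0$, then
every $D$-gauge on $\EL_n(R)$ is bounded by $3^rCD$.
\end{thmA}

The proof joins a given element to the identity by a polynomial path.
After localizing the coefficient ring, we reduce the path to a Mennicke
symbol and write that symbol as a long sum of instances of a reciprocity
law. Reciprocity is bilinear, so a Fourier argument bounds the sum
regardless of its length. The local estimates are then patched.

Several ingredients are borrowed. Mennicke symbols and their relation to
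reciprocity laws come from \cite{bms}, and the treatment of powers from
Carter and Keller (\cite{ck}). The patching follows Quillen and Suslin
(\cite{quillen,suslin}), with the number of patches controlled by the
dimension as in \cite{vaserstein}, and it relies on a theorem of Stepanov
(\cite{stepanov}). Averaging a kernel over an abelian group to get a
spectral measure is done in Proposition~3 of \cite{ozawa}.

\section{Preliminaries on elementary matrices}\label{sec:prelim}
Until the end of Section~\ref{sec:patch} we fix $n\geq3$. The letter $C$
denotes constants which depend only on $n$ and may change from line to line.
For $g,h\in\SL_n(R)$, we write $g\approx h$ if $g^{-1}h$ is a product of at
most $C$ elementary matrices. In any chain of such relations, the number of
steps will be bounded in terms of $n$.

By Suslin's theorem (\cite{suslin}), $\EL_n(R)$ is normal in $\SL_n(R)$ for
every ring $R$. Apply this to a generic $g$ and a generic $a$, over the ring
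$\IZ[g_{i,j},a]/(\det g-1)$, and then specialize. We find that
$gE_{i,j}(a)g^{-1}\approx1$ over every ring. Hence $\approx$ is compatible
with products and inverses.

We view $\SL_2$ as the lower right block of $\SL_n$. Elements $a,b\in R$ are
\emph{comaximal} if $aR+bR=R$. In that case we choose a matrix
$m(a,b)\in\SL_2(R)$ with first row $(a,b)$. Two choices differ by an
elementary matrix.

\begin{lem}\label{lem:men}
The following hold whenever the terms are defined.
\begin{enumerate}
\item $m(a+\lambda b,b)\approx m(a,b)\approx m(a,b+\lambda a)$, and
$m(a,b)\approx1$ if $a$ or $b$ is a unit.
\item $m(a,bb')\approx m(a,b)m(a,b')$.
\item $m(a,b)\approx m(b,a)$.
\item $m(a,b^k)\approx m(b,a^k)$, uniformly in $k\geq1$.
\end{enumerate}
\end{lem}
\begin{proof}
Column operations give (1). Mennicke's lemma (see \S5 in \cite{bms} or
Chapter VI in \cite{lam}) says that the two sides of (2) agree modulo
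$\EL_n(R)$ for every ring $R$. Applied over
$\IZ[a,b,b',c,d,c',d']/(ad-bc-1,\,ad'-b'c'-1)$, it yields (2).
Next, $m(a,b)\approx m(a,-b)\approx m(b,a)$ by (2) and column operations.

For (4), let $\gamma\in\SL_2(R)$ have first row $(a,b)$. We first show that
\begin{equation}\label{eq:power}
\gamma^k\approx m(a^k,b)\quad\mbox{uniformly in $k$.}
\end{equation}
Define $u,v\in\IZ[\tau]$ by $X^k\equiv u+vX$ modulo $X^2-\tau X+1$.
Taking norms, we get $u^2+uv\tau+v^2=1$. Since $\IZ[\tau]$ is factorial,
$v=v_1v_2$ with $v_1\mid u-1$ and $v_2\mid u+1$. Now specialize $\tau$ to
the trace of $\gamma$. Then $m(u,v)\approx m(1,v_1)m(-1,v_2)\approx1$.
The first row of $\gamma^k=u+v\gamma$ is $(u+va,vb)$, and
$u+va\equiv a^k$ modulo $b$ because $\gamma$ is triangular modulo $b$. Hence
\[
\gamma^k\approx m(u+va,v)\,m(u+va,b)\approx m(u,v)\,m(a^k,b)\approx m(a^k,b).
\]

If $E\in\SL_2(R)$ is a lower triangular elementary matrix, then $\gamma E$
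has first row $(a+\lambda b,b)$. So $(\gamma E)^k\approx\gamma^k$ by
\eqref{eq:power}. Conjugating by
$w=\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)\approx1$,
we get the same for upper triangular $E$. Since $w$ is a product of three
elementary matrices, $(\gamma w)^k\approx\gamma^k$. The first row of
$\gamma w$ is $(-b,a)$, so $m(a^k,b)\approx m((-b)^k,a)$.
Now (4) follows from (1)--(3).
\end{proof}

We will use the following case of Stepanov's theorem on the width of
commutators (\cite{stepanov}; see also the survey \cite{hsvz}).

\begin{thm}[Stepanov]\label{thm:step}
Let $\fa$ be an ideal of a ring $\Lambda$, let $h\in\EL_n(\Lambda)$, and let
$\kappa\in\SL_n(\Lambda)$ be congruent to $1$ modulo $\fa$. Then
$[h,\kappa]=h\kappa h^{-1}\kappa^{-1}$ is a product of at most $C$ matrices
$E_{j,i}(c)E_{i,j}(a)E_{j,i}(-c)$ with $a\in\fa$ and $c\in\Lambda$.
\end{thm}

For a domain $A$, let $\cM\subset A[x]$ be the set of polynomials whose
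leading coefficient is a unit. Let $\Omega\subset\SL_n(A[x])$ be the set of
matrices whose leading principal minors $\Delta_1,\ldots,\Delta_{n-1}$ all
belong to $\cM$. Adding a multiple of a column to a later column, or of a
row to a later row, does not change these minors.

\begin{lem}\label{lem:omega}
Let $A$ be a domain.
\begin{enumerate}
\item For every $g_1\in\EL_n(A)$, there is $g\in\Omega\cap\EL_n(A[x])$ with
$g(0)=1$ and $g(1)=g_1$.
\item If $A$ is semilocal and $g\in\Omega$, then $g\approx m(a,b)$ for some
comaximal $a,b\in A[x]$ with $a\in\cM$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $g\in\Omega$ and $Q\in\cM$, and let $E$ be $E_{i,i+1}(\mu)$ or
$E_{i+1,i}(\mu)$. We claim that there is $h\equiv E$ modulo $Q$ such that
$gh\in\Omega$, where $h$ is a product of at most two elementary matrices
with indices $i,i+1$. In the first case take $h=E$. In the second, let
$\Delta'$ be the minor with rows $1,\ldots,i$ and columns
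$1,\ldots,i-1,i+1$, and take
\[
h=E_{i,i+1}(Qx^N)\,E_{i+1,i}(\mu+Qx^N).
\]
The only leading principal minor which changes is $\Delta_i$. It becomes
$\Delta_i+(\mu+Qx^N)(\Delta'+Qx^N\Delta_i)$, which lies in $\cM$ for large $N$.
This proves the claim. By taking commutators, every elementary matrix is a
product of at most $C$ matrices such as $E$, with indices lying between its
own two indices.

(1) Write $g_1$ as a product of elementary matrices, and multiply each of
their parameters by $x$. Apply the claim to the resulting word, letter by
letter, starting from $1\in\Omega$ and using $Q=x(x-1)$.

(2) Put $Q=g_{1,1}$. The row $(g_{1,2},\ldots,g_{1,n})$ has length at least
two and is unimodular over the semilocal ring $A[x]/Q$. So at most $C$
elementary operations among the columns $2,\ldots,n$ make $g_{1,2}\equiv1$
modulo $Q$. By the claim, we can realize them without leaving $\Omega$ or
changing the first column. Add a multiple of the first column to the second
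to get $g_{1,2}=1$. Then add a multiple of the second column to the first
to get $g_{1,1}=1$; this changes no $\Delta_i$ with $i\geq2$. Clearing the
first row and column, we reach $\diag(1,g')\in\Omega$. Repeat with $g'$
until a block of size two remains.
\end{proof}

\section{Hilbertian pseudo-metrics}\label{sec:hilb}
A pseudo-metric $d$ is Hilbertian if and only if $d^2$ is conditionally
negative definite. This condition passes to pointwise limits.
If $d$ is a $1$-gauge on $\EL_n(R)$, then $d(g,gE)\le2$ for every elementary
$E$. Thus $g\approx h$ implies $d(g,h)\le C$. Consequently, if a map
$f\colon\G\to\EL_n(R)$ satisfies $f(xy)\approx f(x)f(y)$, then $f(1)\approx1$,
and the pull-back $d(f(x),f(y))$ is a $C$-invariant Hilbertian pseudo-metric
on $\G$.

The next lemma is our substitute for bounded generation.

\begin{lem}\label{lem:fourier}
Let $d$ be a $D$-invariant Hilbertian pseudo-metric on a countable abelian
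group $B$. Let $I$ be a finite set, and let $\beta(i,j)\in B$ be given for
distinct $i,j\in I$. For disjoint $V,W\subset I$, put
$\beta(V,W)=\sum_{i\in V,\,j\in W}\beta(i,j)$. Suppose that
\[
d(0,k\beta(V,W))\le D
\]
for all such $V,W$ and all $k\geq1$. Then $d(0,z)\le10D$ for every $z$ in
the subgroup generated by the elements $\beta(i,j)$.
\end{lem}
\begin{proof}
Let $\psi(z)$ be the value of an invariant mean on the bounded function
$x\mapsto d(x,x+z)^2$. Then $\psi$ is conditionally negative definite, and
$|\psi(z)^{1/2}-d(0,z)|\le D$. By the theorems of Schoenberg and Bochner, for
each $t>0$ there is a probability measure $\mu_t$ on $\widehat B$ with
$e^{-t\psi(z)}=\int\chi(z)\,d\mu_t(\chi)$. For disjoint $V$ and $W$,
\[
\mu_t\{\chi:\chi(\beta(V,W))=1\}
=\lim_{K\to\infty}\frac1K\sum_{k=1}^Ke^{-t\psi(k\beta(V,W))}\geq1-4tD^2.
\]
Let $X$ be the set of characters which are nontrivial on some $\beta(i,j)$.
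Choose $(V,W)$ at random, by placing each index independently in $V$, in $W$,
or in neither, with equal probabilities. If $V_0,W_0\subset I\setminus\{i,j\}$
are disjoint, then
\begin{align*}
\beta(i,j)={}&\beta(V_0\cup\{i\},W_0\cup\{j\})-\beta(V_0\cup\{i\},W_0)\\
&-\beta(V_0,W_0\cup\{j\})+\beta(V_0,W_0).
\end{align*}
So each $\chi\in X$ satisfies $\chi(\beta(V,W))\neq1$ with probability at
least $1/9$. Hence $\mu_t(X)\le36tD^2$. For $z$ in the subgroup in question,
\[
1-e^{-t\psi(z)}\le2\mu_t(X)\le72tD^2.
\]
Letting $t\to0$, we obtain $\psi(z)\le72D^2$, and the lemma follows.
\end{proof}

\section{Reciprocity over a semilocal ring}\label{sec:local}
In this section, $R=A[x]$, where $A$ is a countable semilocal domain such that
\begin{equation}\label{eq:hyp}
\mbox{$A$ is local, or all its residue fields have at least four elements.}
\end{equation}
In either case, every element of $A$ is a sum of units. (In the second case,
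use the Chinese remainder theorem.) Our goal is the following estimate.

\begin{thm}\label{thm:local}
Every $1$-gauge $d$ on $\EL_n(R)$ satisfies $d(1,g)\le C$ for all
$g\in\Omega\cap\EL_n(R)$.
\end{thm}

A \emph{point} is a maximal ideal of $R$ which contains a maximal ideal of $A$.
Every point contains a monic polynomial. Conversely, if $a\in\cM$, then
$R/a$ is finite over $A$, so every maximal ideal containing $a$ is a point.
A polynomial is \emph{primitive} if it is nonzero modulo each maximal ideal
of $A$. A primitive polynomial belongs to only finitely many points.

We begin with a semilocal version of an argument of Suslin (\cite{suslin}).

\begin{lem}\label{lem:euclid}
Suppose that elements $\ip{a,b}$ of a group are given for all comaximal
$a\in\cM$ and $b\in R$, in such a way that
\begin{itemize}
\item[(S1)] $b\mapsto\ip{a,b}$ defines a homomorphism on $(R/a)^\times$,
\item[(S2)] $\ip{aa',b}=\ip{a,b}\ip{a',b}$,
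\item[(S3)] $\ip{a,b}=\ip{b,a}$ if $a,b\in\cM$.
\end{itemize}
Then all $\ip{a,b}$ are trivial.
\end{lem}
\begin{proof}
For $\mu\in A^\times$, one has $\ip{a,\mu}=\ip{\mu,a}=1$, since $R/\mu=0$.
This settles the case $\deg a\le1$. We use induction on $l=\deg a\geq2$,
and may assume $\deg b<l$. Note that $b$ is primitive. If $\mu\in A^\times$
and $a'=a+\mu b$, then
\[
\ip{a,b}=\ip{a,a'}=\ip{a',a}=\ip{a',-\mu b}=\ip{a',b}.
\]
By iteration, $\ip{a,b}=\ip{a+\mu b,b}$ for all $\mu\in A$.

Suppose that $b(\alpha)$ is a unit for some $\alpha\in A$. Then we can choose
$\mu$ so that $a+\mu b$ is divisible by $x-\alpha$. So $\ip{a,b}=1$ by (S2)
and the induction hypothesis. Such an $\alpha$ exists when $\deg b\le1$,
because a nonzero polynomial of degree at most one over a field cannot vanish
at both $0$ and $1$.

In general, let $\nu(b)$ be the largest order of vanishing at $x=0$ of the
reductions of $b$ modulo the maximal ideals $\fm$ of $A$. If $\nu(b)=0$, then
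$b(0)$ is a unit and we are done. Otherwise, choose $c$ of degree at most one
with $c\equiv x$ modulo those $\fm$ which contain $b(0)$, and $c\equiv1$
modulo the others. Then $c$ is comaximal with $a$, so $\ip{a,c}=1$. Write
$b\equiv cb'$ modulo $a$, with $\deg b'<l$. Modulo each $\fm$, the polynomial
$b'$ equals $b/x$ or $b$, respectively. Thus $\ip{a,b}=\ip{a,b'}$ and
$\nu(b')=\nu(b)-1$. Repeating this, we reach $\nu=0$.
\end{proof}

By Lemma~\ref{lem:men}, this applies to the classes of the matrices $m(a,b)$
in $\SL_n(R)/\EL_n(R)$. Hence
\begin{equation}\label{eq:inEL}
m(a,b)\in\EL_n(R)\quad\mbox{whenever $a\in\cM$.}
\end{equation}

Distinct irreducible polynomials over $A$ need not be comaximal. We therefore
construct a family which will play the role of the primes.

\begin{lem}\label{lem:primes}
There is a set $\cP\subset\cM$ of pairwise comaximal nonconstant polynomials
with the following property. Let $L_i(\xi)=a_i\xi+b_i$ be at most three affine
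forms, where $a_i\in\cM$ is comaximal with $b_i\in R$, and $a_ib_j-a_jb_i$ is
primitive for $i\neq j$. Then there is $\xi\in R$ such that the $L_i(\xi)$ are
pairwise comaximal and each is a product of distinct members of $\cP$.
\end{lem}
\begin{proof}
If $A$ is local with maximal ideal $\fm$ and $|A/\fm|\le3$, let $\cL$ consist
of the polynomials $x-\alpha$, where $\alpha$ runs over a set of
representatives of $A/\fm$. Otherwise, let $\cL=\emptyset$. By \eqref{eq:hyp},
the points with fewer than four residue classes are exactly the ideals
$(\fm,\ell)$ with $\ell\in\cL$. There are countably many systems of forms.
We start from $\cL$ and treat the systems one at a time, adding finitely many
polynomials at each step.

Let $\cP_0\supset\cL$ be the finite set constructed so far. Let $Z$ be the
finite set of points which contain a member of $\cP_0$ or one of the
$a_ib_j-a_jb_i$ with $i\neq j$. For $z\in Z$, each $L_i$ has at most one zero
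in the field $R/z$. If $|R/z|\geq4$, we prescribe $\xi$ modulo $z$ so that no
$L_i$ vanishes. If $z=(\fm,\ell)$ with $\ell\in\cL$, then $R/z$ contains a value
at which at most one $L_i$ vanishes, since there are at least two values and at
most three forms. If none vanishes there, we prescribe this value. If $L_i$
does, then $a_i$ is invertible in the local ring $R/\ell^2$, and we lift this
value to $R/\ell^2$ so that $L_i(\xi)\equiv\ell$ modulo $\ell^2$.

The moduli of these congruences are pairwise comaximal, and each contains a
monic polynomial. So there is a monic solution $\xi$ of arbitrarily large
degree. We then have $L_i(\xi)=\ell_ip_i$, where $\ell_i$ is the product of
those $\ell\in\cL$ for which we arranged $L_i(\xi)\equiv\ell$ modulo $\ell^2$,
and $p_i\in\cM$ is nonconstant. No point of $Z$ contains $p_i$, so $p_i$ is
comaximal with the members of $\cP_0$. A point containing $L_i(\xi)$ and
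$L_j(\xi)$ with $i\neq j$ would contain $a_ib_j-a_jb_i$. It would belong to $Z$,
contrary to our choices. Thus the $L_i(\xi)$ are pairwise comaximal, and we
add the $p_i$ to $\cP_0$.
\end{proof}

Fix such a set $\cP$. Put $I=\cP\cup A^\times$, and let $H\subset\cM$ be the
monoid generated by $I$. Consider the additively written group
\[
B=\bigoplus_{p\in\cP}(R/p)^\times.
\]
For $v=\mu\prod p^{k_p}\in H$, where $\mu\in A^\times$, and for $c\in R$
comaximal with $v$, let $(v,c)\in B$ be the element whose $p$-component is
$c^{k_p}$ if $k_p>0$ and trivial otherwise. It depends only on $v$ and on $c$
modulo $v$, and it turns products in either variable into sums. Let $T\le B$
be the subgroup generated by the elements
\[
\beta(p,q)=(p,q)-(q,p),\qquad p,q\in I,\ p\neq q.
\]
These are modelled on the tame symbols of Steinberg symbols. Writing $\sim$
for congruence modulo $T$, we have $(v,w)\sim(w,v)$ for all comaximal
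$v,w\in H$. In particular, $(v,\mu)\sim0$ for $\mu\in A^\times$.

\begin{prop}\label{prop:recip}
If $u\in H$ and $a\in\cM$ are comaximal, then $(u,a)\in T$.
\end{prop}
\begin{proof}
We first observe that
\begin{equation}\label{eq:stein}
(p,a)\sim(u,a)\quad\mbox{if $p-u=aq$ with comaximal $p,q\in H$.}
\end{equation}
Indeed, $p,q,u$ are then pairwise comaximal, and
\begin{gather*}
(p,a)+(p,q)=(p,-u)\sim(u,p)=(u,a)+(u,q),\\
(p,q)\sim(q,p)=(q,u)\sim(u,q).
\end{gather*}

Next we show that $(u,a)\sim(u',a)$ if $u'\in H$ and $u-u'=aw$ for some
$w\in R$. After cancelling common factors, we may assume that $u$ and $u'$ are
comaximal. If both are constant, there is nothing to prove. Otherwise they
remain distinct modulo each maximal ideal of $A$, so $w$ is primitive. The forms
\[
\xi,\qquad\xi+w,\qquad a\xi+u
\]
have pairwise determinants $w$, $u$ and $u'$. By Lemma~\ref{lem:primes}, their
values at some $\xi$ are pairwise comaximal elements of $H$. For $p=a\xi+u$, we
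have $p-u=a\xi$ and $p-u'=a(\xi+w)$. So $(u,a)\sim(p,a)\sim(u',a)$ by
\eqref{eq:stein}.

By Lemma~\ref{lem:primes} for the single form $a\xi+b$, every $b$ comaximal
with $a$ is congruent modulo $a$ to some $u\in H$. We can thus define
$\ip{a,b}\in B/T$ as the class of $(u,a)$. Condition (S1) is clear, and (S2)
follows by choosing $u\equiv b$ modulo $aa'$.

To check (S3), let $a,b\in\cM$ be comaximal. By Lemma~\ref{lem:primes}, there
is $q$ such that $q$ and $p=aq+b$ are comaximal elements of $H$. Both are
comaximal with $b$. Since $p\equiv b$ modulo $a$, the class $\ip{a,b}$ is
represented by $(p,a)$. Since $aq\equiv p$ modulo $b$, the class $\ip{b,a}$ is
represented by
\[
(p,b)-(q,b)=(p,-aq)-(q,p)\sim(p,a).
\]
This proves (S3). By Lemma~\ref{lem:euclid}, $\ip{a,u}$ is trivial, as desired.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Lemma~\ref{lem:omega}, $g\approx m(a,b)$ with $a\in\cM$. By
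Lemma~\ref{lem:primes}, there is a product $u$ of distinct members of $\cP$ with
$u\equiv b$ modulo $a$. Then $g\approx m(u,a)$. By Proposition~\ref{prop:recip},
there is a finite set $I_0\subset I$, containing the factors of $u$, such that
$(u,a)$ lies in the subgroup generated by the $\beta(p,q)$ with $p,q\in I_0$.

Let $P$ be the product of the members of $I_0$. The Chinese remainder theorem
identifies $(R/P)^\times$ with the subgroup $B_0\le B$ of elements supported on
$I_0\cap\cP$. For $z\in B_0$, choose a representative $c\in R$ and put
$f(z)=m(P,c)$. By \eqref{eq:inEL} and Lemma~\ref{lem:men}, $f$ takes values in
$\EL_n(R)$ and $f(z+z')\approx f(z)f(z')$.

Let $v$ be a product of distinct members of $I_0$, and write $P=vv'$. If $w$ is
comaximal with $v$, then $(v,w)$ is represented by an element $c$ which is
congruent to $w$ modulo $v$ and to $1$ modulo $v'$. Hence
\begin{equation}\label{eq:f}
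f((v,w))\approx m(v,c)\,m(v',c)\approx m(v,w).
\end{equation}
Now let $V,W\subset I_0$ be disjoint, with products $v$ and $w$. For $k\geq1$,
one has $k\beta(V,W)=(v,w^k)-(w,v^k)$. By \eqref{eq:f} and
Lemma~\ref{lem:men}(4),
\[
f(k\beta(V,W))\approx m(v,w^k)\,m(w,v^k)^{-1}\approx1.
\]
So the pull-back of $d$ by $f$ satisfies the hypotheses of
Lemma~\ref{lem:fourier} with $D=C$. We conclude that $d(f(0),f((u,a)))\le C$.
Since $f(0)\approx1$ and $f((u,a))\approx m(u,a)\approx g$, we are done.
\end{proof}

\section{Property {\TTT} for $\EL_n(R)$}\label{sec:patch}
Let $A=\IZ[t_1,\ldots,t_r]$. Fix a $1$-gauge $d$ on $\EL_n(A)$ and a matrix
$g\in\Omega\cap\EL_n(A[x])$. For $s\in A$, put
\[
\omega(s)=\sup_{a,b\in A}d\big(g(a),g(a+sb)\big)\in[0,+\infty].
\]
Then $\omega(sb)\le\omega(s)$ and $\omega(s+s')\le\omega(s)+\omega(s')$.

\begin{prop}\label{prop:dil}
There is a constant $C_1$, depending only on $n$, with the following property.
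If $S\subset A$ is the complement of a finite nonempty union of prime ideals and
the localization $A_S$ satisfies \eqref{eq:hyp}, then $\omega(s)\le C_1$ for
some $s\in S$.
\end{prop}
\begin{proof}
Let $\Lambda=A_S[x,y]$, and consider its subring
\[
\Lambda'=A[x]+y\Lambda=\bigcup_{s\in S}A[x,y/s].
\]
For $h\in\EL_n(A_S[x])$, put $\partial h=h(x)^{-1}h(x+y)$. This matrix is
congruent to $1$ modulo $y\Lambda$. If $h$ is elementary, then $\partial h$ is
an elementary matrix over $\Lambda'$. In general,
\[
\partial(hh')=[h'(x)^{-1},\partial h]\;\partial h\;\partial h'.
\]
By Theorem~\ref{thm:step}, the commutator is a product of at most $C$ matrices
$E_{j,i}(c)E_{i,j}(a)E_{j,i}(-c)$ with $a\in y\Lambda$ and $c\in\Lambda$.
Given such a matrix, choose $l\notin\{i,j\}$ and $s\in S$ with $sc\in A[x,y]$.
Since $E_{i,j}(a)=[E_{i,l}(s),E_{l,j}(a/s)]$, the matrix equals
\[
\big[E_{j,l}(sc)E_{i,l}(s),\;E_{l,j}(a/s)E_{l,i}(-ac/s)\big].
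\]
This is a product of eight elementary matrices over $\Lambda'$. By induction on
word length, $\partial$ takes values in $\EL_n(\Lambda')$. Moreover,
$\partial(hh')\approx\partial h\,\partial h'$ over $\Lambda'$.

Suppose that $\omega(s)>C_1$ for all $s\in S$. Choose $a_s,b_s\in A$ with
$d(g(a_s),g(a_s+sb_s))>C_1$. Let $\rho_s\colon A[x,y/s]\to A$ be the
homomorphism of $A$-algebras which sends $x$ to $a_s$ and $y/s$ to $b_s$.
Take an ultrafilter on $S$ which contains $s_0S$ for every $s_0\in S$.
A given word in elementary matrices over $\Lambda'$ is defined over $A[x,y/s]$
for almost all $s$. Therefore
\[
d'(h,h')=\lim_s d\big(\rho_s(h),\rho_s(h')\big)
\]
is finite and defines a $1$-gauge on $\EL_n(\Lambda')$. Its pull-back by
$\partial$ is a $C$-gauge on $\EL_n(A_S[x])$. After rescaling,
Theorem~\ref{thm:local} gives $d'(1,\partial g)\le C$. On the other hand,
$\rho_s(\partial g)=g(a_s)^{-1}g(a_s+sb_s)$, so $d'(1,\partial g)\geq C_1-1$.
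This is a contradiction if $C_1$ is large enough in terms of $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gauge}]
By rescaling and pulling back, we may assume that $D=1$ and $R=A$.
Given $g_1\in\EL_n(A)$, take $g$ as in Lemma~\ref{lem:omega}(1).
Call $s\in A$ \emph{good} if $\omega(s)\le C_1$.

Exactly $2^r+3^r$ prime ideals of $A$ have a residue field with fewer than four
elements. Proposition~\ref{prop:dil} applies to each of them separately, and
gives a good element outside it. Let $\fa_0$ be the ideal generated by these
good elements. All primes containing $\fa_0$ have residue fields with at least
four elements.

Suppose that a proper ideal $\fa_j\supset\fa_0$ has been constructed.
Proposition~\ref{prop:dil} gives a good element $s$ outside all the minimal
primes over $\fa_j$. Put $\fa_{j+1}=\fa_j+sA$. Then either $\fa_{j+1}=A$ or
$\dim A/\fa_{j+1}<\dim A/\fa_j$. As $\dim A=r+1$, we reach the unit ideal in at
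most $r+2$ steps. Thus $1$ is a sum of at most $2^r+3^r+r+2\le4\cdot3^r$
multiples of good elements, and
\[
d(1,g_1)=d(g(0),g(1))\le\omega(1)\le4\cdot3^rC_1.
\]
Since $d(h,h')\le d(1,h^{-1}h')+1$, the theorem follows.
\end{proof}

To deduce Theorem~\ref{main}, we recall property {\Tp} from \cite{ozawa}.
Let $K$ be a finite subset of a countable group $\G$ and $\delta>0$. Call a
positive definite kernel $\theta$ on $\G$ \emph{$(K,\delta)$-admissible} if it
equals $1$ on the diagonal and
\[
\sup_{g\in\G}\|g\cdot\theta-\theta\|_{\mathrm{cb}}<\delta,\qquad
\sup_{g^{-1}h\in K}|\theta(g,h)-1|<\delta.
\]
Here $(g\cdot\theta)(x,y)=\theta(g^{-1}x,g^{-1}y)$, and
$\|\cdot\|_{\mathrm{cb}}$ is the Schur multiplier norm, which dominates the
supremum norm. Property {\Tp} means that for each $\e>0$ there is a pair
$(K,\delta)$ whose admissible kernels all satisfy $\sup|\theta-1|<\e$.
It implies property {\TTT} and passes to finite index subgroups
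(Theorems 1 and 6 in \cite{ozawa}).

\begin{proof}[Proof of Theorem~\ref{main}]
We prove that $\EL_n(R)$ has property \Tp. The pair
$(\EL_2(R)\ltimes R^2,R^2)$ has relative property (T) by \cite{shalom:bdd}, and
hence relative property {\Tp} by Proposition~3 in \cite{ozawa}. As in the first
half of the proof of Theorem~5 there, which does not use bounded generation,
this gives the following. For each $\e>0$ there is $(K,\delta)$, with
$\delta<\e$, such that every admissible $\theta$ satisfies
$|\theta(E,1)-1|<\e$ for all elementary matrices $E$.

Write such a kernel as $\theta(x,y)=\ip{F(x),F(y)}$ with unit vectors $F(x)$,
and put $d(x,y)=\|F(x)-F(y)\|$. Since $d^2=2-2\Re\theta$, the pseudo-metric $d$
is a $(2\e)^{1/2}$-gauge. If $R$ is generated by $r$ elements, then
Theorem~\ref{gauge} yields
\[
|\theta(x,y)-1|\le d(x,y)\le3^rC(2\e)^{1/2}
\]
for all $x$ and $y$. As $\e$ is arbitrary, this is property \Tp.
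\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The composition of a quasi-homomorphism with a wq-cocycle is a wq-cocycle, so
(1) follows from Theorem~\ref{main}; see Theorem~A in \cite{ozawa} and the
examples preceding it. For (2), a quasimorphism is at bounded distance from a
homogeneous one. By Theorem~\ref{main}, the latter is bounded, hence zero, on
$\EL_n(R_0)$ for every finitely generated subring $R_0\subset R$. These subgroups
exhaust $\EL_n(R)$. The last assertion follows from Bavard's duality theorem
(see \cite{calegari}).
\end{proof}

\section{Noncommutative rings}\label{sec:nc}
We prove Theorem~\ref{noncomm} by means of the Dieudonn\'e determinant.
Recall that, for a division ring $K$, this is a homomorphism
$\GL_N(K)\to K^\times/[K^\times,K^\times]$ which is trivial on elementary
matrices and sends $\hat t=\diag(t,1,\ldots,1)$ to the class of $t$.
The next lemma rests on a comparison of commutator lengths in $\GL_N(K)$ and
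$K^\times$, for which explicit estimates were given by Gvozdevsky
(\cite{gvozdevsky}). We include a short qualitative argument.

\begin{lem}\label{lem:dieu}
Let $K$ be a division ring and $N\geq2$. For every quasimorphism $\varphi$ on
$K^\times$, there is a quasimorphism $\Phi$ on $\GL_N(K)$ with
$\Phi(\hat t)=\varphi(t)$ for all $t\in K^\times$.
\end{lem}
\begin{proof}
By Gaussian elimination, there is $L=L(N)$ such that every $g\in\GL_N(K)$ is a
product of at most $L$ elementary matrices followed by a matrix $\hat t$.
Choose such a $t=\tau(g)$ for each $g$, with $\tau(\hat t)=t$.
Diagonal matrices normalize the set of elementary matrices. So, for
$t=\tau(gh)^{-1}\tau(g)\tau(h)$, the matrix $\hat t$ is a product of at most
$3L$ elementary matrices.

We claim that the elements $t$ with this last property are products of a
bounded number of commutators in $K^\times$. Otherwise, choose such elements
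$t_j$ so that $t_j$ is not a product of $j$ commutators. They define an element
$t$ of an ultrapower of $K$, which is again a division ring. The matrix $\hat t$
is a product of elementary matrices over this ring, so its Dieudonn\'e
determinant is trivial. Thus $t$ is a product of some finite number of
commutators. The same number then suffices for almost all $t_j$, a contradiction.

A quasimorphism is bounded on products of a bounded number of commutators.
Hence $\Phi=\varphi\circ\tau$ is a quasimorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{noncomm}]
Let $F$ be the free group on $a,b$, equipped with a bi-invariant total order.
The Mal'cev--Neumann series with rational coefficients and well-ordered support
in $F$ form a division ring $K\supset\IZ F$ (see \S14 in \cite{lam:nc}).
Taking the least element of the support is a homomorphism $v\colon K^\times\to F$
which is the identity on $F$. Let $\psi$ be a homogeneous quasimorphism on $F$
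with $\psi([a,b])\neq0$ (see \cite{calegari}). Lemma~\ref{lem:dieu}, applied to
$\psi\circ v$, gives a quasimorphism $\Phi$ on $\GL_{5n}(K)$ which is unbounded
on the powers of $\diag([a,b],1,\ldots,1)$.

Let $\Lambda=M_5(\IZ F)$, so that $\EL_n(\Lambda)\subset\GL_{5n}(K)$.
For units $u,w\in\Lambda$, Whitehead's lemma gives
\[
\diag([u,w],1)=\diag(u,u^{-1})\diag(w,w^{-1})\diag((wu)^{-1},wu)\in\EL_2(\Lambda).
\]
Taking $u=\diag(a,1,1,1,1)$ and $w=\diag(b,1,1,1,1)$, we see that $\Phi$ is
unbounded on $\EL_n(\Lambda)$.

It remains to recall why $\Lambda$ is generated by two elements.
Let $(c_1,c_2,c_3,c_4)=(a,a^{-1},b,b^{-1})$, and put
\[
X=\sum_{i=1}^4e_{i,i+1},\qquad Y=e_{5,1}+\sum_{i=1}^4c_ie_{i,2}.
\]
Then $YX^4Y=e_{5,1}$ and $X^ie_{5,1}X^j=e_{5-i,1+j}$ for $0\le i,j\le4$.
Also, $e_{i,i}Ye_{2,2}=c_ie_{i,2}$ for $i\le4$. So $X$ and $Y$ generate
$\Lambda$. Hence $\EL_n(\IZ\ip{x,y})$ surjects onto $\EL_n(\Lambda)$, and we
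pull $\Phi$ back.
\end{proof}

\begin{rem}
Question 2.9 in \cite{mimura:tt} also asks about $\Sp_{2l}(\IZ[t])$. There the
answer is negative, because of the classical rotation number. This is a
homogeneous quasimorphism $\mu$ on the universal cover of $\Sp_{2l}(\IR)$ which
is nonzero on the fundamental group (see \cite{calegari}). Lift the path $g(t)$,
$0\le t\le1$, to a path $\tilde g$ in the cover. Then
$\mu(\tilde g(1))-\mu(\tilde g(0))$ is independent of the lift, and it is a
quasimorphism in $g$. It is unbounded on the powers of
$(E_{1,2}(t)E_{2,1}(-t)E_{1,2}(t))^4\in\SL_2(\IZ[t])\subset\Sp_{2l}(\IZ[t])$,
which is a non-contractible loop.
\end{rem}

\end{document}
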